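\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theoremlet}{Theorem}
\renewcommand{\thetheoremlet}{\Alph{theoremlet}}
\newtheorem{corollarylet}[theoremlet]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{definitionnonum}{Definition}
\theoremstyle{remark}
\newtheorem*{remarknonum}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Wo}{W^{\circ}}

\begin{document}

\title[Manifolds with Many Totally Geodesic Submanifolds]{Negatively Curved
Manifolds with Many Large Totally Geodesic Submanifolds are Symmetric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed, real analytic $n$--manifold of negative curvature with
infinitely many maximal closed totally geodesic submanifolds of dimension
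$k\geq 2$. We prove that $M$ is locally symmetric and arithmetic if $k>n/2$,
if $k\geq 2\log _{2}n+3$, or if the curvature is strictly quarter--pinched.
In these cases this confirms a conjecture of Filip, Fisher, and Lowe, who
treated hypersurfaces.
\end{abstract}

\maketitle

Every closed manifold of negative curvature has infinitely many closed
geodesics. Totally geodesic submanifolds of higher dimension are rare.
Answering a question of Spivak, Murphy and Wilhelm showed that a generic
metric on a closed manifold of dimension $n\geq 4$ has none of dimension
between $2$ and $n-1$ (\cite{MW}; see \cite{LP} and \cite{EW}, which cover
$n=3$). One would like to know which metrics are exceptional, and in
particular which have infinitely many.

Call a closed, immersed, totally geodesic submanifold \emph{maximal} if it is
proper and lies in no other proper one. Among locally symmetric spaces of
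rank one, only arithmetic ones can have infinitely many maximal submanifolds
of dimension $\geq 2$. This is due to Bader--Fisher--Miller--Stover in the
real and complex hyperbolic cases (\cite{BFMS1}, \cite{BFMS2}, cf. also
\cite{MM}), and the other lattices are all arithmetic (\cite{Cor},
\cite{GS}). In variable curvature, Filip, Fisher, and Lowe proved that a
closed, analytic, negatively curved manifold of dimension $\geq 3$ with
infinitely many closed totally geodesic \emph{hypersurfaces} is hyperbolic
\cite{FFL}. They conjectured a generalization: infinitely many maximal
submanifolds should force local symmetry in any codimension (see
\cite[Section 4]{FFL} and \cite[Section 1.1]{Han}). We know of no published
case of this in codimension greater than one.

We prove it for analytic metrics whenever the dimension of the submanifolds
is at least logarithmic in $n$, and in all dimensions under a pinching
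assumption. The precise condition involves the Radon--Hurwitz numbers. For
$k\geq 2$ let $\delta (k)=2^{m}$, where $m$ is the number of integers
$0<j\leq k-2$ congruent to $0,1,2,$ or $4$ modulo $8$. Thus
\begin{equation*}
\delta (2),\ldots ,\delta (9)=1,2,4,4,8,8,8,8,\qquad \delta (k+8)=16\,\delta
(k).
\end{equation*}

\begin{definitionnonum}
Let $M$ be a closed $n$--manifold of negative curvature. An integer
$k\in \{2,\ldots ,n-1\}$ is admissible for $M$ if at least one of the
following holds.

\begin{enumerate}
\item[(a)] $k>n/2$.

\item[(b)] $n-k<\delta (k)$.

\item[(c)] After rescaling, $-4<\sec _{M}\leq -1$.
\end{enumerate}
\end{definitionnonum}

Since $\delta (k)\geq 2^{(k-3)/2}$, Condition (b) holds if
$k\geq 2\log _{2}n+3$. For example, $k=20$ is admissible for all
$21\leq n\leq 1043$. If $k$ is admissible, then so are $k+1,\ldots ,n-1$.

\begin{theoremlet}
\label{main thm}Let $M$ be a closed, real analytic Riemannian manifold of
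negative curvature, and let $k$ be admissible for $M$. If $M$ has infinitely
many maximal closed totally geodesic submanifolds of dimension $k$, then $M$
is locally symmetric and arithmetic.
\end{theoremlet}

A locally symmetric space that satisfies (c) has constant curvature. So we
get a statement with no restriction on dimension or codimension.

\begin{corollarylet}
A closed, real analytic manifold with $-4<\sec \leq -1$ either has constant
curvature or has only finitely many maximal closed totally geodesic
submanifolds of dimension $\geq 2$.
\end{corollarylet}

Theorem \ref{main thm} comes from a description of all closed totally
geodesic submanifolds of admissible dimension, maximal or not.

\begin{theoremlet}
\label{structure thm}Let $M$ and $k$ be as in the first sentence of Theorem
\ref{main thm}. There are finitely many closed, locally symmetric, totally
geodesic submanifolds $N_{1},\ldots ,N_{m}$ of $M$, possibly including $M$
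itself, such that all but finitely many closed totally geodesic submanifolds
of dimension $\geq k$ lie in one of the $N_{j}$.
\end{theoremlet}

Indeed, if infinitely many maximal submanifolds lie in $N_{j}$, then
$N_{j}=M$, and arithmeticity follows from the results quoted above.

The first step toward Theorem \ref{structure thm} does not need analyticity.
It concerns the infinitesimal deformations of a totally geodesic submanifold
of the universal cover $\tilde{M}$.

\begin{definitionnonum}
A Jacobi section of a totally geodesic submanifold $S\subset \tilde{M}$ is a
smooth normal vector field along $S$ whose restriction to every geodesic of
$S$ is a Jacobi field. We write $\J(S)$ for the space of Jacobi sections.
\end{definitionnonum}

\begin{theoremlet}
\label{smooth thm}Let $M$ be a closed, smooth manifold of negative curvature.
A closed totally geodesic submanifold of admissible dimension is locally
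symmetric if its lift to $\tilde{M}$ has a nonzero Jacobi section.
\end{theoremlet}

We will deduce Theorem \ref{structure thm} from the following statement.

\bigskip

\noindent \textbf{Containment Assertion. }\emph{Let $M$ be analytic and $k$
admissible. Among any infinitely many closed totally geodesic submanifolds of
dimension $k$, infinitely many lie in a single closed, locally symmetric,
totally geodesic submanifold of $M$.}

\bigskip

Section \ref{notation} fixes notation. Section \ref{infinitesimal} studies
Jacobi sections and proves Theorem \ref{smooth thm}. Section \ref{local}
constructs symmetric totally geodesic submanifolds, and Section \ref{global}
shows that they close up.

Here is the idea. If a nonzero invariant space of Jacobi sections of a closed
submanifold restricts injectively to one geodesic, then it carries a
$(k-1)$--sphere of pairwise transverse subspaces. Adams's theorem rules this
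out under (b), and a H\"{o}lder estimate rules it out under (c). So some
nonzero Jacobi section vanishes along a geodesic. The Wronskian of two Jacobi
sections is a Killing field, and this makes the submanifold symmetric. Next
we take the analytic closure $W$ of the unit tangent bundles of our
submanifolds. On $W$ we bracket the stable and unstable vectors that come
from parallel fields of curvature $-1$. The brackets again come from parallel
fields of constant curvature, so they integrate to symmetric totally geodesic
submanifolds. A geodesic determines the submanifold built on it. If these
submanifolds could move, we would therefore meet the forbidden sphere of
transverse subspaces again.

\begin{remarknonum}
Several ingredients have antecedents. Passing to an analytic closure, and the
use of the frame flow in Section \ref{global}, come from \cite{FFL}.
Radon--Hurwitz numbers entered the theory of totally geodesic foliations in
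\cite{Ferus}, and transverse spheres are studied in connection with Anosov
representations, for example in \cite{ER}. The pinching estimate is in the
spirit of \cite{HP}. That orthogonal trajectories identify totally geodesic
fibers isometrically goes back to \cite{Her}. Parallel fields of curvature
$-1$ are the subject of hyperbolic rank rigidity (\cite{Ham}, \cite{CNS}),
where $-1$ is assumed to be an extremal curvature; we make no such
assumption. Invariant tensors are shown to vanish by comparing growth rates
in \cite{Kan}.
\end{remarknonum}

\begin{remarknonum}
We make no claim for dimensions that are not admissible, or for Theorems
\ref{main thm} and \ref{structure thm} without analyticity. The three
conditions mark a real limit of the method. The lines in the complex,
quaternionic, and Cayley hyperbolic planes do carry transverse spheres. They
have $k=n/2$ and $-4\leq \sec \leq -1$, and in the last two cases
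$n-k=\delta (k)$.
\end{remarknonum}

\section{Notations and Conventions\label{notation}}

We write $M=\tilde{M}/\Gamma $ for a closed, connected Riemannian
$n$--manifold with
\begin{equation*}
-\beta ^{2}\leq \sec \leq -\alpha ^{2}<0.
\end{equation*}
Under Condition (c) we can take $\beta <2\alpha $. The letter $C$ stands for
various constants.

A \emph{geodesic subspace} is a complete, connected, totally geodesic
submanifold of $\tilde{M}$ of dimension $\geq 2$. It is \emph{closed} if its
stabilizer in $\Gamma $ acts on it cocompactly. Closed totally geodesic
submanifolds of $M$ correspond to $\Gamma $--orbits of closed geodesic
subspaces, and one lies in another if suitable lifts do. Objects on the unit
tangent bundle $UM$ are lifted to $U\tilde{M}$ without change of notation,
and $US$ also denotes the image in $UM$ of the unit tangent bundle of $S$.

For $v\in UM$, let $\gamma _{v}$ be its geodesic and $R_{v}=R(\cdot ,v)v$ its
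Jacobi operator. Let $w_{t}$ be the parallel field along $\gamma _{v}$ with
$w_{0}=w$. The geodesic flow is $\varphi _{t}$, and its generator is $X$. We
identify
\begin{equation*}
T_{v}UM=\R X\oplus v^{\perp }\oplus v^{\perp },
\end{equation*}
where $(w,w^{\prime })\in v^{\perp }\oplus v^{\perp }$ is the Jacobi field
$J$ with $J(0)=w$ and $J^{\prime }(0)=w^{\prime }$. The vectors
$(0,w^{\prime })$ are those tangent to the fibers of $\pi :UM\rightarrow M$.
If $J$ is perpendicular to $\gamma _{v}$ and bounded on $[0,\infty )$, then
\begin{equation}
|J(t)|\leq e^{-\alpha (t-s)}|J(s)|\quad \text{for all }t\geq s.
\label{decay}
\end{equation}
In particular, if $J$ is bounded on $\R$, then $J=0$.

A geodesic subspace $S$ is \emph{normalized} if it is a symmetric space whose
largest sectional curvature is $-1$. In that case, for each $v\in US$,
\begin{equation}
\begin{array}{c}
v\text{ and the }(-1)\text{--eigenspace of }R_{v}|_{TS}\text{ generate }
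T_{\pi (v)}S \\
\text{under the product }(a,b,c)\mapsto R(a,b)c.
\end{array}
\label{generate}
\end{equation}
In constant curvature there is nothing to prove. In the other rank one
spaces, the $(-4)$--eigenspace is spanned by the vectors $R(a,b)v$ with $a,b$
in the $(-1)$--eigenspace.

We use three facts about a compact, real analytic manifold. Its ring of
analytic functions is Noetherian \cite{Fri}. Analytic vector bundles over it
are spanned by global analytic sections \cite{Gra}. Every closed subanalytic
subset is the image, under an analytic map, of a compact analytic manifold of
the same dimension \cite[Theorem 0.1]{BM}.

\section{The Infinitesimal Analysis\label{infinitesimal}}

The metric need only be smooth in this section, until Lemma \ref{families}.
Let $S$ be a geodesic subspace and $\xi \in \J(S)$. Polarizing the Jacobi
equation and using the Ricci identity gives
\begin{equation}
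\nabla _{a,b}^{2}\xi =\tfrac{1}{2}\left( R(a,b)\xi -R(\xi ,a)b-R(\xi
,b)a\right) \quad \text{for }a,b\in TS.  \label{hessian}
\end{equation}
Set $\Vert \xi \Vert _{x}^{2}=|\xi (x)|^{2}+|\nabla \xi (x)|^{2}$.

\begin{lemma}
\label{basic}Let $\xi \in \J(S)$, and let $\gamma $ be a geodesic of $S$.

\begin{enumerate}
\item $\Vert \xi \Vert _{y}\leq e^{C\,\mathrm{dist}(x,y)}\Vert \xi \Vert
_{x}$. So each $\Vert \cdot \Vert _{x}$ is a norm, and $\J(S)$ is finite
dimensional.

\item If $\xi $ vanishes along $\gamma $, then $\nabla \xi $ is parallel
along $\gamma $.

\item If $\xi (x)=0$, then the kernel of $\nabla \xi (x)$ is closed under
$(a,b,c)\mapsto R(a,b)c$.

\item If $\xi \circ \gamma $ is bounded on $[0,\infty )$, then
$\Vert \xi \Vert _{\gamma (t)}$ has a limit $\ell $ as $t\rightarrow \infty $,
and
\begin{equation*}
\left\vert \,\Vert \xi \Vert _{\gamma (t)}-\ell \,\right\vert \leq
Ce^{-\alpha t}\Vert \xi \Vert _{\gamma (0)}\quad \text{for }t\geq 0.
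\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{hessian}), $|\nabla ^{2}\xi |\leq C|\xi |$. This gives Parts 1 and
2, and together with (\ref{decay}) it gives Part 4.

For Part 3, put $A=\nabla \xi (x)$ and suppose $Aa=Ab=Ac=0$. Differentiating
(\ref{hessian}) at $x$ gives
$\nabla _{a,b,c}^{3}\xi =\nabla _{b,a,c}^{3}\xi =0$. By the Ricci identity,
the difference of these two terms is $R(a,b)Ac-A\left( R(a,b)c\right) $. So
$A\left( R(a,b)c\right) =0$.
\end{proof}

Now fix a closed geodesic subspace $L$ of dimension $k$, with stabilizer $H$,
and an $H$--invariant linear subspace $E\subset \J(L)$. For a geodesic
$\gamma $ of $L$ and a point $\zeta $ of the ideal boundary $\partial L$, set
\begin{eqnarray*}
E_{\gamma } &=&\left\{ \xi \in E\mid \xi \circ \gamma =0\right\} , \\
N_{\zeta } &=&\left\{ \xi \in E\mid \Vert \xi \Vert \text{ is bounded along
a ray to }\zeta \right\} , \\
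N_{\zeta }^{\prime } &=&\left\{ \xi \in E\mid \Vert \xi \Vert \text{ tends
to }0\text{ along a ray to }\zeta \right\} .
\end{eqnarray*}
By Part 1 of Lemma \ref{basic}, the choice of ray does not matter.

\begin{lemma}
\label{constant dim}The spaces $N_{\zeta }$ and $N_{\zeta }^{\prime }$ have
constant dimensions $p$ and $p^{\prime }$, and they depend continuously on
$\zeta $. For every geodesic $\gamma $ of $L$, with endpoints $\eta $ and
$\zeta $, we have $E_{\gamma }=N_{\eta }\cap N_{\zeta }$ and
\begin{equation*}
\dim E_{\gamma }=2p-\dim E=p-p^{\prime }.
\end{equation*}
\end{lemma}

\begin{proof}
Represent $\zeta $ by the ray $c$ from a fixed base point. By (\ref{decay})
and Part 4 of Lemma \ref{basic}, $\xi \in N_{\zeta }$ if and only if
$|\xi (c(t))|\leq |\xi (c(0))|$ for all $t\geq 0$. This is a closed condition
on $(\zeta ,\xi )$. The convergence in Part 4 is locally uniform, so
$\xi \in N_{\zeta }^{\prime }$ is also a closed condition. Hence both
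dimensions are upper semicontinuous and $H$--invariant. As $H$ acts minimally
on $\partial L$, they are constant, and continuity follows.

A bounded Jacobi field vanishes, and $\Vert \xi \Vert $ is constant along
$\gamma $ for $\xi \in E_{\gamma }$. So
$E_{\gamma }=N_{\eta }\cap N_{\zeta }$ and
$E_{\gamma }\cap N_{\zeta }^{\prime }=0$. Therefore
\begin{equation}
2p-\dim E\leq \dim E_{\gamma }\leq p-p^{\prime }.  \label{sandwich}
\end{equation}
The outer terms do not depend on $\gamma $, so it suffices to show that both
inequalities are equalities for one $\gamma $.

Let $\gamma $ be the axis of some $h\in H$. Then $h$ preserves a norm on
$E_{\gamma }$. The quotient $E/E_{\gamma }$ embeds equivariantly in the
perpendicular Jacobi fields along $\gamma $, where $h$ has no eigenvalue of
modulus one. So $E=E_{\gamma }\oplus E_{+}\oplus E_{-}$, where $E_{+}$ and
$E_{-}$ are the sums of the generalized eigenspaces of modulus greater and
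less than one. Since $\Vert \xi \Vert _{h^{j}x}=\Vert h^{-j}\xi \Vert _{x}$,
we can label the endpoints so that $E_{+}\subset N_{\zeta }^{\prime }$ and
$E_{-}\subset N_{\eta }^{\prime }$. It follows that
\begin{equation*}
N_{\zeta }=E_{\gamma }\oplus E_{+},\qquad N_{\eta }=E_{\gamma }\oplus
E_{-},\qquad N_{\zeta }^{\prime }=E_{+},
\end{equation*}
and equality holds throughout (\ref{sandwich}).
\end{proof}

\begin{proposition}
\label{obstruction}Suppose that $E\neq 0$ and that $E_{\gamma }=0$ for one
geodesic $\gamma $ of $L$. Then $\dim E=2p$, and the following hold.

\begin{enumerate}
\item $p\leq \dim \left\{ \xi (x)\mid \xi \in E\right\} $ for every $x\in L$.

\item $\delta (k)$ divides $p$.

\item $\beta \geq 2\alpha $.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{constant dim}, $\dim E=2p$, $N_{\zeta }=N_{\zeta }^{\prime }$,
and $E=N_{\eta }\oplus N_{\zeta }$ whenever $\eta \neq \zeta $.

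If $\xi \in N_{\zeta }$ and $\xi (x)=0$, then by (\ref{decay}) $\xi $
vanishes along the geodesic through $x$ that ends at $\zeta $. So $\xi =0$,
which proves Part 1.

Fix distinct $\zeta _{0},\zeta _{1}\in \partial L$ and a horosphere
$\Sigma \cong \R^{k-1}$ of $L$ centered at $\zeta _{0}$. For $z\in \Sigma $,
let $\gamma _{z}$ be the geodesic from $\zeta _{0}$ with $\gamma _{z}(0)=z$.
The space $N_{\gamma _{z}(\infty )}$ is the graph of a linear map
$B(z):N_{\zeta _{1}}\rightarrow N_{\zeta _{0}}$ that depends continuously on
$z$. By transversality,
\begin{equation}
B(z)-B(z^{\prime })\text{ is invertible whenever }z\neq z^{\prime }.
\label{invertible}
\end{equation}

Thus $z\mapsto B(z)-B(-z)$ is an odd map $S^{k-2}\rightarrow GL(p,\R)$. It
trivializes the sum of $p$ copies of the tautological line bundle $\lambda $
over $\R P^{k-2}$. By \cite[Theorem 7.4]{Ad}, the class $\lambda -1$ has
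order $\delta (k)$ in $\widetilde{KO}(\R P^{k-2})$. This proves Part 2.

For Part 3, let $z$ and $z^{\prime }$ lie in a fixed compact part of
$\Sigma $, at intrinsic distance $\varepsilon <1$. Define $T$ by
$e^{\beta T}=1/\varepsilon $. By comparison \cite{HI}, $\gamma _{z}(T)$ and
$\gamma _{z^{\prime }}(T)$ are at distance at most $1$. Let
$\xi \in N_{\zeta _{1}}$ have norm one in some fixed norm. Part 4 of Lemma
\ref{basic}, with $\ell =0$, gives
\begin{equation*}
\Vert \xi +B(z)\xi \Vert _{\gamma _{z}(T)}\leq Ce^{-\alpha T},\qquad \Vert
\xi +B(z^{\prime })\xi \Vert _{\gamma _{z^{\prime }}(T)}\leq Ce^{-\alpha T}.
\end{equation*}
By Part 1 of that lemma, $\chi =(B(z)-B(z^{\prime }))\xi $ satisfies
$\Vert \chi \Vert _{\gamma _{z}(T)}\leq Ce^{-\alpha T}$. But
$\chi \in N_{\zeta _{0}}$, so we can apply Part 4 again, going backwards from
$\gamma _{z}(T)$. This yields
\begin{equation*}
\Vert \chi \Vert _{z}\leq Ce^{-2\alpha T}=C\varepsilon ^{2\alpha /\beta }.
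\end{equation*}
If $\beta <2\alpha $, then $B$ is locally H\"{o}lder with exponent greater
than one, and so is constant. This contradicts (\ref{invertible}).
\end{proof}

The values of $\delta $ show that $\delta (k)\geq k-1$, with equality only
for $k=2,3,5,9$. Consequently,
\begin{equation}
\begin{array}{c}
\text{if (a) or (b) holds, then }n-k\leq \delta (k)\text{,} \\
\text{and equality forces }n\in \{3,5,9,17\}.
\end{array}
\label{numerology}
\end{equation}

\begin{proof}[Proof of Theorem \protect\ref{smooth thm}]
Let $L$ be the lift and $E=\J(L)\neq 0$. We first show that at each $x\in L$
some nonzero $\xi \in E$ vanishes. This is clear if $E_{\gamma }\neq 0$ for
all $\gamma $. Otherwise Proposition \ref{obstruction} applies. Then (c)
fails, and (\ref{numerology}) gives $\dim E\geq 2\delta (k)>n-k$, so
evaluation at $x$ has a kernel.

Choose $x$ where evaluation has maximal rank. Near $x$ the values of the
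elements of $E$ form a smooth subbundle $\nu $ of the normal bundle. Take
$\xi \neq 0$ with $\xi (x)=0$, and $w\in T_{x}L$ with $\nabla _{w}\xi \neq 0$.
As $\xi $ is a section of $\nu $ that vanishes at $x$, we have
$\nabla _{w}\xi \in \nu _{x}$. So $\nabla _{w}\xi =\chi (x)$ for some
$\chi \in E$. Consider the one--form
\begin{equation*}
\theta =\langle \nabla \xi ,\chi \rangle -\langle \xi ,\nabla \chi \rangle
\end{equation*}
on $L$. Along any geodesic $\gamma $, the function $\theta (\gamma ^{\prime })$
is the Wronskian of two Jacobi fields, so it is constant. Hence $\theta $ is
dual to a Killing field, which is nonzero because
$\theta (w)=|\nabla _{w}\xi |^{2}$.

Thus the isometry group of $L$ is not discrete. By a theorem of Eberlein, the
universal cover of a closed, negatively curved manifold is symmetric if its
isometry group is not discrete (\cite{Eb}, see also \cite[Theorem 1.3]{FW}).
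\end{proof}

Analyticity supplies the Jacobi sections that Theorem \ref{smooth thm} needs.

\begin{lemma}
\label{families}Let $M$ be analytic, and fix $k\geq 2$.

\begin{enumerate}
\item The geodesic subspaces of dimension $k$ fall into finitely many
isometry classes.

\item Up to the action of $\Gamma $, only finitely many closed geodesic
subspaces $L$ of dimension $k$ have $\J(L)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a $k$--plane $P$ tangent to $\tilde{M}$, the set $\exp (P)$ is an
analytic submanifold. Integrate the squared norm of its second fundamental
form over the unit ball of $P$. This defines an analytic function on the
Grassmann bundle of $M$. Its zero set $Z$ consists of the planes tangent to
geodesic subspaces. So $Z$ is covered by the images of finitely many
connected analytic manifolds $T_{1},\ldots ,T_{m}$.

An analytic arc in $T_{j}$ gives an analytic family $S_{t}$ of geodesic
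subspaces. Parametrize them locally so that the variation field is normal to
each $S_{t}$. Since the second fundamental forms vanish, the induced metric
does not depend on $t$. The $S_{t}$ are complete, simply connected, and
analytic, so they are all isometric. This proves Part 1.

Suppose $S_{0}=L$ and the family is not constant. Over any ball in $L$, and
for small $t$, the subspace $S_{t}$ is the normal graph of a section
$t^{q}\xi +O(t^{q+1})$. Here $q\geq 1$ and $\xi \neq 0$ do not depend on the
ball, by analyticity. The field $\xi $ solves the linearization of the
equation for totally geodesic graphs, which is
$\nabla _{a,a}^{2}\xi +R(\xi ,a)a=0$. So $\J(L)\neq 0$.

Now let $L$ be closed with $\J(L)=0$, and choose $T_{j}$ whose image contains
a plane tangent to $L$. The planes tangent to $L$ form a compact analytic
submanifold of the Grassmann bundle. By the last paragraph it contains the
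image of an open subset of $T_{j}$, and hence the image of all of $T_{j}$. So
there are at most $m$ such $L$.
\end{proof}

\section{The Local Construction\label{local}}

From now on $M$ is analytic. This section is devoted to the following result,
in which $k\geq 2$ is arbitrary.

\begin{proposition}
\label{local prop}Let $L_{1},L_{2},\ldots $ be closed, normalized geodesic
subspaces of dimension $k$. After passing to a subsequence, there is an
analytic set $W\subset UM$ that contains every $UL_{i}$, and an analytic
submanifold $\Wo\subset W$ that meets every $UL_{i}$ and whose complement in
$W$ is analytic. Moreover, there is an integer $l$, and for each $v\in \Wo$ a
normalized geodesic subspace $S(v)$ of dimension $l$, such that the following
hold.

\begin{enumerate}
\item $v\in US(v)\subset W$. The tangent space of $S(v)$ at $\pi (v)$ depends
analytically and $\Gamma $--equivariantly on $v$.

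\item If $w\in v^{\perp }$, and both $e^{t}w_{t}$ and $e^{-t}w_{t}$ are
Jacobi fields that lie in $T_{v}\Wo$, then $w$ is tangent to $S(v)$.

\item If $S^{\prime }$ is normalized and $v\in US^{\prime }\subset W$, then
$S^{\prime }\subset S(v)$.
\end{enumerate}
\end{proposition}

Let $\mathcal{O}$ be the ring of analytic functions on $UM$. Each subsequence
determines the ideal of functions that vanish on all of its $UL_{i}$. Since
$\mathcal{O}$ is Noetherian, we can pass to a subsequence whose ideal $\p$ is
maximal among these. Let $W$ be the zero set of $\p$. Then
\begin{equation}
\text{a function in }\mathcal{O}\text{ that vanishes on infinitely many }
UL_{i}\text{ lies in }\p.  \label{dense}
\end{equation}
The same therefore holds for sections of analytic bundles: they vanish on $W$
if they vanish on infinitely many $UL_{i}$. The ideal $\p$ is invariant under
the flow. It is prime, by (\ref{dense}), because each $UL_{i}$ is connected.

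Call a subset of $W$ \emph{Zariski open} if it has the form
$W\cap \{h\neq 0\}$ with $h\in \mathcal{O}$. Two nonempty Zariski open sets
meet. A nonempty Zariski open set meets all but finitely many $UL_{i}$, and
it meets them in dense open subsets. The set where a family of analytic
sections has maximal rank on $W$ is Zariski open, as one sees by summing the
squares of finitely many minors.

\begin{lemma}
\label{regular}Let $v\in W$ be a point where the span of
$\{df\mid f\in \p\}$ has maximal dimension. Near $v$, the set $W$ is an
analytic submanifold whose tangent space is the common kernel of these $df$.
\end{lemma}

\begin{proof}
Choose $f_{1},\ldots ,f_{m}\in \p$ whose differentials at $v$ are a basis of
the span. They cut out a submanifold $V$ near $v$. For analytic vector fields
$Y_{0},\ldots ,Y_{m}$ on $UM$, define a vector field $Y$ by
$Yf_{0}=\det (Y_{a}f_{b})_{0\leq a,b\leq m}$. Fields of this form are tangent
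to $V$ and span $T_{v}V$. They preserve $\p$, because $m$ is maximal. So
every $f\in \p$ vanishes to infinite order at $v$ along $V$, and $W=V$ near
$v$.
\end{proof}

For $w\in v^{\perp }$ put $w^{\pm }=(w,\pm w)\in T_{v}UM$. For $v\in W$
define
\begin{equation*}
D_{v}=\left\{ w\in v^{\perp }\;\middle|\;
\begin{array}{l}
R_{\gamma _{v}^{\prime }(t)}w_{t}=-w_{t}\text{ for all }t\text{, and} \\
df(w^{+})=df(w^{-})=0\text{ for all }f\in \p
\end{array}
\right\} .
\end{equation*}
For $w\in D_{v}$, the vector $w^{\pm }$ is the Jacobi field
$e^{\pm t}w_{t}$. It follows that $D$ is parallel along geodesics. If
$f_{1},\ldots ,f_{r}$ generate $\p$, then $D_{v}$ is the kernel of the
nonnegative quadratic form
\begin{equation*}
w\longmapsto \int_{0}^{1}|R_{\gamma _{v}^{\prime }(t)}w_{t}+w_{t}|^{2}\,dt
+\sum_{j}\left( df_{j}(w^{+})^{2}+df_{j}(w^{-})^{2}\right) ,
\end{equation*}
which is defined and analytic on all of $UM$.

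Let $W_{1}$ be the set of points as in Lemma \ref{regular} at which this form
also has maximal rank on $W$. It is a nonempty, Zariski open, flow invariant
manifold, and $D$ is an analytic bundle over it. We have $D\neq 0$, since
$W_{1}$ meets some $UL_{i}$ and $L_{i}$ is normalized. By Cramer's rule, $D$
is spanned at each point of $W_{1}$ by analytic sections $w$ of $v^{\perp }$
that are defined on all of $UM$ and take values in $D$ along $W$. Indeed, the
solutions given by Cramer's rule fail to lie in the kernel only by minors of
the next size, and these vanish on $W$. We call such sections \emph{global}.

On $W_{1}$ we have the flow invariant distribution
\begin{equation*}
F^{1}=\R X\oplus D^{+}\oplus D^{-}\subset TW_{1}.
\end{equation*}

\begin{lemma}
\label{mixed}If $w$ and $u$ are sections of $D$, then $[w^{+},u^{-}]$ is a
section of $F^{1}$.
\end{lemma}

\begin{proof}
The class $b(w,u)$ of $[w^{+},u^{-}]$ modulo $F^{1}$ is tensorial in $w$ and
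$u$. Since $d\varphi _{t}(w^{+})=e^{t}w_{t}^{+}$ and
$d\varphi _{t}(u^{-})=e^{-t}u_{t}^{-}$, we have
\begin{equation*}
d\varphi _{t}\,b(w,u)=b(w_{t},u_{t}).
\end{equation*}
The orthogonal complement of $D$ in $v^{\perp }$ is parallel and invariant
under $R_{v}$. So $T_{v}UM/F^{1}$ is the space of Jacobi fields with values
in this complement. If $v\in W_{1}$ is periodic, the display shows that the
Jacobi field $b(w,u)$ is bounded, and hence zero.

Periodic vectors are dense in $UL_{i}$, so $b=0$ on each $UL_{i}\cap W_{1}$.
Let $d$ be the rank of $D$, and let $w,u,w_{1},\ldots ,w_{d}$ be global
sections. Then
\begin{equation*}
\lbrack w^{+},u^{-}]\wedge X\wedge w_{1}^{+}\wedge w_{1}^{-}\wedge \cdots
\wedge w_{d}^{+}\wedge w_{d}^{-}
\end{equation*}
is analytic on $UM$ and vanishes on all but finitely many $UL_{i}$. By
(\ref{dense}) it vanishes on $W$. Thus $b=0$ on $W_{1}$.
\end{proof}

Set $F^{0}=\R X$ and $F^{j+1}=F^{j}+[F^{1},F^{j}]$. These are flow invariant,
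and they are spanned by iterated brackets of $X$ and the fields $w^{\pm }$
with $w$ global. Let $\Wo\subset W_{1}$ be the set where
$F^{1},\ldots ,F^{n+1}$ all have maximal rank. It is nonempty, Zariski open,
and flow invariant. We discard the finitely many $L_{i}$ for which $UL_{i}$
misses $\Wo$.

The next lemma is the heart of the construction.

\begin{lemma}
\label{flag}Over $\Wo$ there are analytic subbundles
$D_{1}=D,D_{2},\ldots ,D_{n}$ of $v^{\perp }$ with the following properties.
For $u\in D_{j}$ we write $u^{\pm }=(u,\pm ju)$.

\begin{enumerate}
\item $D_{j}$ is parallel along geodesics, and $R_{v}=-j^{2}$ on $D_{j}$.

\item $F^{j}=F^{j-1}\oplus D_{j}^{+}\oplus D_{j}^{-}$.

\item $[D_{1}^{-},D_{j}^{+}]$ and $[D_{1}^{+},D_{j}^{-}]$ lie in $F^{j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $j=1$ follows from Lemma \ref{mixed}. Assume the statements up to
$j$, and put $q=j+1$. For $w\in D_{1}$ and $u\in D_{j}$, let $b_{\pm }(w,u)$
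be the class of $[w^{\pm },u^{\pm }]$ modulo $F^{j}$. These classes are
tensorial. By Parts 2 and 3 and the flow invariance of $F^{j}$, they span
$F^{q}/F^{j}$. They satisfy
\begin{equation}
d\varphi _{t}\,b_{\pm }(w,u)=e^{\pm qt}\,b_{\pm }(w_{t},u_{t}).
\label{weight}
\end{equation}

Identify $T_{v}UM/F^{j}$ with the Jacobi fields that take values in the
orthogonal complement of $D_{1}\oplus \cdots \oplus D_{j}$ in $v^{\perp }$.
Let $y_{\pm }(t)$ be the initial value of the Jacobi field
$b_{\pm }(w_{t},u_{t})$. It is a vector at $\gamma _{v}(t)$. By
(\ref{weight}), the Jacobi field $b_{\pm }(w,u)$ equals
$e^{\pm qt}y_{\pm }(t)$.

The vector fields $w^{+}-w^{-}=(0,2w)$ and $u^{+}-u^{-}=(0,2ju)$ on $\Wo$
project to zero in $M$. So their bracket does too. By Part 3, the class of
this bracket is $b_{+}(w,u)+b_{-}(w,u)$. Hence $y_{+}=-y_{-}$, and we call
this field $y$. Both $e^{qt}y$ and $e^{-qt}y$ are Jacobi fields, which means
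that
\begin{equation*}
y^{\prime \prime }\pm 2qy^{\prime }+q^{2}y+R_{\gamma _{v}^{\prime }}y=0
\end{equation*}
for both signs. Therefore $y$ is parallel and
$R_{\gamma _{v}^{\prime }}y=-q^{2}y$.

Let $D_{q}$ be the span of all the vectors $y(0)$. We have shown that
$b_{\pm }(w,u)=\pm y(0)^{\pm }$. This proves Parts 1 and 2 for $q$, and
$D_{q}$ has constant rank because $F^{q}$ does.

Modulo $F^{j}$, a section of $D_{q}^{+}$ is locally a combination of brackets
$[w^{+},u^{+}]$. For a section $z$ of $D_{1}$, the Jacobi identity gives
\begin{equation*}
\lbrack z^{-},[w^{+},u^{+}]]=[[z^{-},w^{+}],u^{+}]+[w^{+},[z^{-},u^{+}]].
\end{equation*}
By Lemma \ref{mixed} and Part 3 for $j$, both terms on the right lie in
$[F^{1},F^{j}]\subset F^{q}$. So $[D_{1}^{-},D_{q}^{+}]\subset F^{q}$. The
other inclusion is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \protect\ref{local prop}]
The $D_{j}$ are mutually orthogonal in an $(n-1)$--dimensional space. So some
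$D_{j+1}$ vanishes, and then $F=F^{j}$ is involutive. With
$\mathbb{D}=D_{1}\oplus \cdots \oplus D_{j}$ we have
$F=\R X\oplus \mathbb{D}\oplus \mathbb{D}$. Let $l-1$ be the rank of
$\mathbb{D}$, and set
\begin{equation*}
S(v)=\exp \left( \R v\oplus \mathbb{D}_{v}\right) \subset \tilde{M}.
\end{equation*}

Let $\Lambda $ be a small piece of the leaf of $F$ through $v$. It has
dimension $2l-1$, and $\pi |_{\Lambda }$ has constant rank $l$. So
$S_{0}=\pi (\Lambda )$ is an $l$--dimensional submanifold. Since $X$ is
tangent to $\Lambda $, each $u\in \Lambda $ is tangent to $S_{0}$, and
$\gamma _{u}$ stays in $S_{0}$ for a short time. By dimension, $\Lambda $ is
open in $US_{0}$. Thus the second fundamental form of $S_{0}$ vanishes on an
open set of vectors at each point, and $S_{0}$ is totally geodesic.

By Part 1 of Lemma \ref{flag}, $(\nabla _{u}R)(\cdot ,u)u$ vanishes on
$TS_{0}$ for $u\in \Lambda $. Being polynomial in $u$, it vanishes for all
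$u\in TS_{0}$. This implies that $S_{0}$ is locally symmetric
\cite[Proposition 2.35]{Bes}.

Near $\pi (v)$ the submanifolds $S_{0}$ and $S(v)$ agree. By analytic
continuation, $S(v)$ is a symmetric geodesic subspace and $US(v)\subset W$.
It is normalized because $D_{1}\neq 0$. This proves Part 1.

Part 2 holds because such a $w$ lies in $D_{v}$. For Part 3, note that the
$(-1)$--eigenspace of $R_{v}$ in $TS^{\prime }$ lies in $D_{v}$. So
$S^{\prime }\subset S(v)$ by (\ref{generate}).
\end{proof}

\section{The Global Construction\label{global}}

Let $k$ be admissible, and let $L_{1},L_{2},\ldots $ be closed geodesic
subspaces of dimension $k$ in distinct $\Gamma $--orbits. By Lemma
\ref{families} and Theorem \ref{smooth thm}, we can pass to a subsequence of
mutually isometric symmetric spaces. We rescale the metric so that they are
normalized, and apply Proposition \ref{local prop}. By Part 3 of that
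proposition, each $L_{i}$ lies in some $S(u)$. The same part gives, for
$u,v\in \Wo$,
\begin{equation}
u\in US(v)\quad \Longrightarrow \quad S(u)=S(v).  \label{unique}
\end{equation}

Fix $L=L_{1}$, its stabilizer $H$, and a vector $v\in UL\cap \Wo$. Put
$S=S(v)\supset L$. For $h\in H$ we have $hv\in US\cap \Wo$, so
$hS=S(hv)=S$. Hence $H$ preserves
\begin{equation*}
E=\left\{ \xi \in \J(S)\mid \xi \circ \gamma _{u}\in T_{u}\Wo\text{ for all }
u\in US\cap \Wo\right\} .
\end{equation*}

\begin{lemma}
\label{iso}The map $\xi \mapsto \xi \circ \gamma _{v}$ induces an isomorphism
\begin{equation*}
E\longrightarrow T_{v}\Wo/T_{v}US.
\end{equation*}
\end{lemma}

\begin{proof}
A Jacobi field along a geodesic of $S$ is the sum of one tangent to $S$ and
one normal to $S$. The tangent ones lie in $TUS$. So the target is the space
of Jacobi fields $J\in T_{v}\Wo$ that are normal to $S$.

Given such a $J$, choose a curve $v_{s}$ in $\Wo$ with initial velocity $J$.
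Let $\xi $ be the normal component of the variation field of the family
$S(v_{s})$ at $s=0$. Any $u\in US$ extends to a curve $u_{s}\in US(v_{s})$,
and this curve lies in $W$. The normal component of the Jacobi field of the
variation $\gamma _{u_{s}}$ is $\xi \circ \gamma _{u}$. Therefore
$\xi \in \J(S)$, and $\xi \circ \gamma _{u}\in T_{u}\Wo$ when $u\in \Wo$. So
$\xi \in E$, and $\xi \circ \gamma _{v}=J$. This proves surjectivity.

Now suppose that $\xi \in E$ vanishes along $\gamma _{v}$. By Lemma
\ref{basic}, $A=\nabla \xi $ is parallel along $\gamma _{v}$, and $Av=0$. Let
$w$ be a $(-1)$--eigenvector of $R_{v}$ in $TS$. Choose a curve $u_{s}$ in
$US\cap \Wo$ through $v$ whose initial velocity is the Jacobi field
$e^{\pm t}w_{t}$. The Jacobi fields $\xi \circ \gamma _{u_{s}}$ lie in
$T_{u_{s}}\Wo$, and the one at $s=0$ is zero. Their covariant derivative in
$s$ at $s=0$ is therefore again a Jacobi field, and it lies in $T_{v}\Wo$.
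This derivative is
\begin{equation*}
\nabla _{e^{\pm t}w_{t}}\xi =e^{\pm t}(Aw)_{t}.
\end{equation*}
By Part 2 of Proposition \ref{local prop}, $Aw$ is tangent to $S$. It is also
normal to $S$, so $Aw=0$. Now (\ref{generate}) and Part 3 of Lemma
\ref{basic} give $A=0$. Thus $\Vert \xi \Vert _{\pi (v)}=0$ and $\xi =0$.
\end{proof}

\begin{proof}[Proof of the Containment Assertion]
There are two cases.

\medskip \noindent \textbf{Case 1: $E=0$.} By Lemma \ref{iso},
$\dim \Wo=2l-1$. The closure of $\Wo$ is a compact subanalytic set of the
same dimension, so $\Wo$ has finite volume.

Let $S^{\prime }=S(u)$ for some $u\in \Wo$, and let $\Gamma ^{\prime }$ be
its stabilizer. The complement of $\Wo$ in $US^{\prime }$ is a proper
analytic subset, so it has measure zero. By (\ref{unique}),
$(US^{\prime }\cap \Wo)/\Gamma ^{\prime }$ injects into $\Wo\subset UM$, and
subspaces in different $\Gamma $--orbits have disjoint images. Summing over
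the orbits, we get
\begin{equation*}
\sum \mathrm{vol}\left( US^{\prime }/\Gamma ^{\prime }\right) \leq
\mathrm{vol}\left( \Wo\right) <\infty .
\end{equation*}
The injectivity radius of $S^{\prime }/\Gamma ^{\prime }$ is at least that of
$M$. So each $S^{\prime }/\Gamma ^{\prime }$ is compact, and there are only
finitely many of them. One of them contains the images of infinitely many
$L_{i}$.

\medskip \noindent \textbf{Case 2: $E\neq 0$.} By Lemma \ref{iso},
restriction to $L$ identifies $E$ with an $H$--invariant subspace of $\J(L)$
that has $E_{\gamma _{v}}=0$. Its elements are normal to $S$. So by
Proposition \ref{obstruction}, Condition (c) fails, and $\dim E=2p$ with
\begin{equation*}
\delta (k)\leq p\leq n-l\leq n-k.
\end{equation*}
By (\ref{numerology}) these are all equalities, and $n\in \{3,5,9,17\}$. Thus
$l=k$ and
\begin{equation*}
\dim \Wo=(2k-1)+2(n-k)=2n-1.
\end{equation*}
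It follows that $W=UM$ and that $\Wo$ is dense. Taking limits, every unit
vector is tangent to a geodesic subspace of dimension $k$.

We finish this case as in \cite{FFL}. We may assume that $M$ is oriented.
Consider the oriented orthonormal frames whose first $k$ vectors span a plane
tangent to a geodesic subspace. They form a closed set that is invariant
under the frame flow and projects onto $UM$. By the theorem of Brin and
Gromov \cite{BG}, the frame flow of a closed, negatively curved manifold of
odd dimension $n\neq 7$ is ergodic. So some frame has a dense orbit. The flow
commutes with $SO(n-1)$, so every oriented frame with the same first vector
has a dense orbit. Our set therefore contains all oriented frames.

Thus every $k$--plane is tangent to a totally geodesic submanifold. By
Cartan's axiom of planes (see \cite[Theorem 2]{FFL}), $M$ has constant
curvature, and $M$ itself is the required submanifold.
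\end{proof}

\begin{proof}[Proof of Theorem \protect\ref{structure thm}]
All of $k,\ldots ,n-1$ are admissible. So by Lemma \ref{families} and Theorem
\ref{smooth thm}, all but finitely many closed totally geodesic submanifolds
of dimension $\geq k$ are locally symmetric. Order the locally symmetric ones
by inclusion, counting $M$ among them if it is locally symmetric. By
dimension, each lies in a maximal element of this ordered set. If there were
infinitely many maximal elements, then infinitely many would have the same
admissible dimension. The Containment Assertion would place infinitely many
of those in a single member of the set, which is absurd. So there are
finitely many maximal elements, and we take them as $N_{1},\ldots ,N_{m}$.
\end{proof}

\end{document}
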